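# Dominance of simultaneous word maps on simple groups of large rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Breuillard, Green, Guralnick and Tao asked which pairs of words define a dominant double word map on a semisimple group. They observed that dominance fails when both words lie in a subgroup generated by two conjugate elements. We prove that this is the only obstruction for simple groups of sufficiently large rank, and we give the corresponding criterion for any number of words.

## 1. Introduction

Algebraic groups are connected and defined over $\mathbb C$. Let $F$ be free on $x_1,\dots,x_d$, with $d\ge2$. Words $w_1,\dots,w_k\in F$ define a map $(w_1,\dots,w_k):G^d\to G^k$.

**Previous results.** For $k=1$ and $w_1\ne1$, this map is dominant for every semisimple $G$ (Borel [Bo]). Problem 2 of [BGGT] asks for a characterization of the dominant pairs in $F_2$. The general sufficient conditions known to me are the following, each valid for all semisimple $G$.

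* The words are independent in $H_1(F,\mathbb Q)$ (differentiate at the identity).
* $w_1=[x_1,x_2]\cdots[x_{2g-1},x_{2g}]$ with $g\ge2$, and $w_2$ is outside the normal closure of $w_1$ (Bou-Rabee and Larsen [BL, Theorem 1.1]).
* $w_1,\dots,w_{k-1}$ are distinct letters and $w_k$ is outside their normal closure (Gordeev, Kunyavskii and Plotkin [GKP]).

Part (1) of the next theorem is the observation of [BGGT]. Part (2) is new.

**Theorem A.** *Let $w_1,w_2\in F$.*

1. *If $w_1,w_2\in\langle u,gug^{-1}\rangle$ for some $u,g\in F$, then $(w_1,w_2)$ is dominant for no nontrivial semisimple group.*
2. *Otherwise there is $r_0$ such that $(w_1,w_2)$ is dominant for every simple group of rank at least $r_0$.*

Call $K\le F$ *conjugacy closed* if elements of $K$ that are conjugate in $F$ are conjugate in $K$.

**Theorem B.** *For $w_1,\dots,w_k\in F$ the following are equivalent.*

1. *$(w_1,\dots,w_k)$ is dominant for all simple groups of sufficiently large rank.*
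2. *It is dominant for some simple groups of arbitrarily large rank.*
3. *Every subgroup of $F$ of rank at most $k$ containing $w_1,\dots,w_k$ has rank exactly $k$ and is conjugacy closed.*

In large rank, the theorem of Bou-Rabee and Larsen thus takes the following sharp form.

**Corollary C.** *Suppose $w_1\neq1$ is primitive in every two-generator subgroup containing it. Then $(w_1,w_2)$ is dominant for all simple groups of large rank if and only if $w_2$ lies in no subgroup $\langle w_1,gw_1g^{-1}\rangle$.*

The hypothesis says that $w_1$ has primitivity rank at least 3. Primitivity rank is additive for products of words in disjoint letters [Pu]. So the corollary covers the surface words of [BL] and the word $x^2y^2z^2$. It also covers the words $h(x)h(x')$ asked about at the end of [BL, §4], when $h\ne1$ is not a proper power.

Unlike the earlier results, ours require large rank, and the proof gives no explicit $r_0$. Some restriction is necessary: Theorem A(2) fails for $\mathrm{SL}_2$ (see §7).

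**Method.** The differential of a word map is its Fox Jacobian evaluated in the adjoint representation. In the essential case, the module presented by the Jacobian is a simple torsion module and is not self-dual (§6). For such modules we prove a vanishing theorem by deforming block diagonal representations to second order (§5). Sections 2–4 prepare that argument.

## 2. Torsion modules and pencils

Put $R=\mathbb C[F]$ and $X_n=\mathrm{Hom}(F,\mathrm{GL}_n)$. We regard points of $X_n$ as left $R$-modules. "Generic" means "in a suitable nonempty Zariski open set". Unadorned tensor products are over $\mathbb C$, with the diagonal action.

Submodules of free $R$-modules are free [Co]. Hence finitely generated submodules of finitely presented modules are finitely presented. Each finitely presented $N$ has a resolution $0\to R^r\to R^s\to N\to0$, and we put $\chi(N)=s-r$.

Fix a bi-invariant order on $F$. Let $D$ be the Malcev–Neumann division ring of series $\sum a_gg$ with well-ordered support. By Lewin [Le], the division closure of $R$ in $D$ is the universal division ring of fractions of $R$. So a square matrix over $R$ is invertible over $D$ exactly when it does not factor through a free module of smaller rank.

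For such an invertible $s\times s$ matrix $A$, we call $N_A=R^s/R^sA$ a *torsion module*, following Cohn. For any module $Y$, the matrix defines $A(Y):Y^s\to Y^s$, with kernel $\mathrm{Hom}_F(N_A,Y)$.

Equivalently, a finitely presented $N$ is torsion if $D\otimes_RN=\mathrm{Tor}_1^R(D,N)=0$. Since $\mathrm{Tor}_2$ vanishes, we have two consequences.

* Torsion modules are closed under kernels, images, cokernels and extensions.
* A finitely generated submodule $N'$ of a torsion module has $\chi(N')\ge0$, with equality exactly when $N'$ is torsion.

"Simple" will mean simple in the category of torsion modules. Note that $\mathrm{Hom}_F(N_A,R)=0$.

If $A=\sum A_gg$, put $A^\vee=\sum A_g^Tg^{-1}$. This presents the torsion module $N_A^\vee=\mathrm{Ext}^1_R(N_A,R)$, and $A^\vee(Y)=A(Y^*)^T$ for finite-dimensional $Y$.

**Lemma 2.1.** *Let $E$ be a finite-dimensional subspace of a finitely presented module $N$. For all large $n$ there is a homomorphism from $N$ to some $V\in X_n$ that is injective on $E$.*

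*Proof.* Enlarge $E$ to the span of the translates of the generators by a large ball in $F$. Extend each partial isomorphism $x_i:E\cap x_i^{-1}E\to E$ to an automorphism of $E$. The defining relations of $N$ hold in the resulting module. Now add trivial summands. ∎

Taking $N=R$, a generic representation of large dimension is faithful on any given finite-dimensional subspace of $R$.

Put $x_0=1$. A *pencil* of size $s$ is a matrix $A=\sum_{i=0}^dA_ix_i$, with $A_i\in M_s(\mathbb C)$, that is invertible over $D$. We view the $A_i$ as maps of row vectors from the space $P$ of relations to the space $E$ of generators. Every torsion module is presented by a pencil, as one sees by repeatedly introducing generators $e'=x_i^{\pm1}e$.

For a subspace $E'\subset E$, put $P'=\{p:pA_i\in E'\text{ for all }i\}$. Invertibility gives $\dim P'\le\dim E'$. Call $E'$, and the subpencil $(P',E')$, *tight* if equality holds. Tight subspaces are closed under sums and intersections. They give block triangular forms of $A$, and hence torsion submodules of $N_A$.

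Call $A$ *stable* if only $0$ and $E$ are tight. Every pencil is block triangular with stable diagonal blocks. The $1\times1$ pencils $cx_i$ are called *trivial*. If $A$ is stable, then $A^\vee$ is a stable pencil for the basis $x_i^{-1}$.

The irreducibility and uniqueness statements in the next lemma are versions of theorems of Helton, Klep and Volčič [HKV]. We need the extra information given by a direct proof.

**Lemma 2.2.** *Let $A$ be a pencil of size $s$, and let $n>s^2$.*

*(a) For $V\in X_n$ outside a set of codimension at least 2, every $f\in\mathrm{Hom}_F(N_A,V)$ has $\ker(f|_E)$ tight.*

*(b) Suppose $A$ is stable and nontrivial. Then $\det A(V)$ is irreducible in $\mathbb C[X_n]$. Denote its zero set by $\mathcal H(N_A)$. The pairs $(V,f)$ with $f|_E$ injective form an irreducible variety dominating $\mathcal H(N_A)$. At a generic point of $\mathcal H(N_A)$, the kernels of $A(V)$ and $A(V)^T$ are lines, each spanned by a tuple of $s$ independent vectors. In particular, $E$ embeds in $N_A$.*

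*(c) Nonisomorphic nontrivial stable pencils of sizes $s,s'$ have different hypersurfaces when $n>(s+s')^2$.*

*Proof.* Work homogeneously on $\mathcal Y=M_n(\mathbb C)^{d+1}$. Left multiplication identifies its open subset $\mathrm{GL}_n^{d+1}$ with $\mathrm{GL}_n\times X_n$. Consider the pairs $((V_i),f)$ with $0\ne f:E\to\mathbb C^n$ and
$$\sum_iV_if(pA_i)=0\qquad(p\in P).$$
Suppose $E'=\ker f$ has codimension $r$, and the associated $P'$ has codimension $r'\ge r$. For fixed $f$ these equations impose exactly $r'n$ independent linear conditions on $(V_i)$. So the stratum with given $r,r'$ has dimension at most
$$\dim\mathcal Y-(r'-r)n+r(s-r).$$
Since $f$ can be rescaled, strata with $r'>r$ have images of codimension at least 2 in $\mathcal Y$. This proves (a).

If $A$ is stable, the only remaining stratum has $f$ injective. It is a vector bundle over the space of injective maps, so it is irreducible of dimension $\dim\mathcal Y$. Therefore the determinant is nonzero, its zero set is irreducible, and the generic kernel there is spanned by an injective $f$. The same argument for the transposed pencil gives a cokernel vector $h$ with independent components.

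At such a point the differential of the determinant is a nonzero multiple of $(\dot V_i)\mapsto\sum(A_i)_{pq}h_p\dot V_if_q$, which is nonzero. So the determinant is an irreducible polynomial of degree $sn$. It has no zero on $\mathrm{GL}_n^{d+1}$ only if it equals $c\det V_i$, which forces $A$ to be trivial. This proves (b).

In (c), the direct sum of the two pencils has just four tight subspaces, so its variety of pairs has dimension at most $\dim\mathcal Y$. A common hypersurface would give dimension at least $\dim\mathcal Y+1$. ∎

By block triangularity, $\det A(V)\not\equiv0$ for every pencil when $n>s^2$.

**Lemma 2.3.** *Let $A'$ be a nontrivial stable pencil, and let $A$ be a pencil whose generator space $E$ embeds in $N_A$. Every embedding $\phi:N_{A'}\to N_A$ comes from an isomorphism of $A'$ onto a tight subpencil of $A$.*

*Proof.* Let $P',E'$ be the spaces of $A'$. Use the tree with white vertices $g$ and black vertices $\hat g$ ($g\in F$), in which $\hat g$ is joined to $gx_0,\dots,gx_d$. Generators sit at white vertices and relations at black ones. Thus $N_A/E$ is a direct sum of $d+1$ subspaces, one for each branch at the white vertex $1$.

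For each $j$ we have $E'=\sum_{i\ne j}P'A'_i$. Otherwise a hyperplane containing this sum would be tight, and $A'$ would be trivial. The relations now give
$$E'\subset\sum_{i\ne j}\sum_{l\ne i}x_i^{-1}x_lE'.$$
Iterating without backtracking, $E'$ lies in a sum of translates $gE'$ with $g$ arbitrarily distant and outside the $j$th branch. So $\phi(E')$ has zero component in that branch. This holds for every $j$, and hence $\phi(E')\subset E$.

For $p\in P'$, write $\sum x_i\phi(pA_i')=qA$ with $q=\sum gq_g$ and $q_g\in P$. Suppose a farthest vertex $\hat g$ of the support of $q$ from $\hat1$ is different from $\hat1$. Then $q_gA_i=0$ for all but one $i$. The remaining $q_gA_i$ vanishes in $N_A$, so it is zero too. Thus $q_g=0$, a contradiction. Hence $q\in P$, and $\phi$ is an embedding of pencils. ∎

Consequently, simple torsion modules correspond bijectively, up to isomorphism, to nontrivial stable pencils. Every torsion module has finite length.

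## 3. Tensoring with a representation

Write $A^{-1}=\sum B_gg$ over $D$, with $B_g:E\to P$. Let $\Sigma\subset\mathrm{End}(E)\times F$ be the semigroup generated by the pairs $(B_gA_i,gx_i)$. Then

$$E'\text{ is tight}\iff E'\text{ is }\Sigma\text{-invariant}.\tag{1}$$

Indeed, the inverse of a block triangular matrix is block triangular. Conversely, if $E'$ is invariant, then $A$ and $A^{-1}$ restrict to inverse maps, over $D$, between $\sum_gE'B_g$ and $E'$.

For a module $W$, write $wg=g^{-1}w$. The module $N_A\otimes W$ is presented by the pencil $A_W$ with coefficients $p\otimes w\mapsto pA_i\otimes wx_i$. Its inverse has coefficients $B_g\otimes g$. Thus (1) holds for $A_W$, with $(b,g)\in\Sigma$ acting as $b\otimes g$.

For $u\ne1$ not a proper power and $\lambda\in\mathbb C^*$, put $L(u,\lambda)=R/R(u-\lambda)$. These modules are said to be of *cyclic type*. This class is closed under duality.

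**Lemma 3.1.** *(a) $L(u,\lambda)$ is simple. If $L(u,\lambda)\cong L(u',\lambda')$, then $u'$ is conjugate to $u^{\pm1}$.*

*(b) A simple torsion module containing an eigenvector of some $g\ne1$ is of cyclic type.*

*(c) Suppose a simple torsion module $T$ maps nontrivially to $\mathrm{Ind}_C^FY$, with $C$ cyclic or trivial. Then $C\neq1$, the module $Y$ has a $C$-eigenvector, and $T$ is of cyclic type.*

*Proof.* (a) After inversion and conjugation, assume $u>1$ and $u=\prod_{t=1}^sx_{i_t}^{-1}x_{j_t}$, where $i_t\ne j_t\ne i_{t+1}$ cyclically. The module has relations $x_{i_t}e_t=x_{j_t}e_{t+1}$, with $e_{s+1}=\lambda^{-1}e_1$.

The inverse of this pencil is a geometric series whose terms are the labels of paths running forward around the cyclic word. As $u$ is not a proper power, a long label determines both endpoints. So every matrix unit is a multiple of some $B_g$, and the pencil is stable. An eigenvector of $u'$ in $L(u,\lambda)$ gives a finite $u'$-orbit in $F/\langle u\rangle$, which proves the second assertion.

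(b) This follows from $R/R(u^t-\mu)\cong\bigoplus_{\lambda^t=\mu}L(u,\lambda)$.

(c) We may assume $Y$ is finitely generated. It is then the sum of a free module and, when $C\ne1$, a finite-dimensional module $Y_0$. The image of $T$ lies in $\mathrm{Ind}\,Y_0$, whose composition factors are of cyclic type. ∎

**Proposition 3.2.** *Let $S$ be a simple torsion module not of cyclic type, with stable pencil $A$. For all large $m$:*

*(a) $A_W$ is stable for generic $W\in X_m$;*

*(b) for every simple torsion module $T$, the set of $W\in X_m$ for which $T$ embeds in $S\otimes W$ lies in a closed set of codimension at least 2.*

*The bound on $m$ does not depend on $T$.*

*Proof.* By (1), $\Sigma$ acts irreducibly on $E$. Let $E_0$ be the image of an element of least positive rank. By irreducibility there are finitely many $\sigma_j=(b_j,g_j)\in\Sigma$ with $Eb_j=E_0$ and $\bigcap\ker b_j=0$. Put
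$$\Sigma_0=\{(b,g)\in\Sigma:Eb=E_0b=E_0\}.$$
Minimality of the rank shows that if $(b,g)\in\Sigma$ and $E_0b\ne0$, then $(b,g)\sigma_j\in\Sigma_0$ for some $j$. Let $\Gamma\le F$ be generated by the second coordinates of $\Sigma_0$.

We claim that $\Gamma$ is nonabelian. Consider the $\Sigma$-invariant subspace $E'\subset E\otimes\mathbb C[F/\Gamma]$ generated by $E_0\otimes[\Gamma]$. It involves only $\Gamma$ and the cosets $g_j\Gamma$, so it is finite-dimensional. So is $\sum_g E'(B_g\otimes g)$, because the $A_i$ are jointly injective. As in (1), these two spaces form a pencil. Its torsion module maps nontrivially to $S\otimes\mathbb C[F/\Gamma]=\mathrm{Ind}_\Gamma^FS$. If $\Gamma$ were cyclic or trivial, the proof of Lemma 3.1(c) would give an eigenvector in $S$ of some $g\neq1$. This contradicts Lemma 3.1(b).

Every nonzero tight subspace of $E\otimes W$ meets $E_0\otimes W$ nontrivially, as we see by applying the $\sigma_j$.

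(a) By [BGGT, Theorem 1.1] there is $W:F\to\mathrm{SL}_m$ under which every nonabelian subgroup has Zariski dense image. The closure of $\Sigma_0$ in $\mathrm{GL}(E_0)\times\mathrm{SL}(W)$ is a group surjecting onto $\mathrm{SL}(W)$. For $m>s$ it contains $1\times\mathrm{SL}(W)$, by dimension and simplicity. A nonzero tight subspace therefore contains some $e\otimes W$ with $e\neq0$, and hence all of $E\otimes W$. Stability is an open condition.

(b) Choose noncommuting second coordinates $u,v$ of elements of $\Sigma_0$. For large $t$, the primitive roots of $u$ and $u'=u^tv$ are not conjugate, even up to inversion. Indeed, their axes are distinct and overlap in an arbitrarily long segment, whereas distinct translates of the axis of $u$ have bounded overlap.

Fix a product of generators of $\Sigma$ representing $(b,u)\in\Sigma_0$. If $T$ embeds in $S\otimes W$, Lemma 2.3 realizes the pencil of $T$ on a tight subspace $E'\subset E\otimes W$. The eigenvalues of our product on $E'$ depend only on $T$. On $E'\cap(E_0\otimes W)\ne0$ it acts as the invertible operator $b|_{E_0}\otimes u$.

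Hence $W(u)$ has an eigenvalue in a finite set independent of $W$. The same holds for $W(u')$. Thus $W$ lies in one of finitely many intersections of two hypersurfaces belonging to nonisomorphic modules of cyclic type. Their sizes depend only on $u,u'$, so Lemma 2.2(c) applies. ∎

For such $S$ put
$$\Delta(V,W)=\det A(\mathrm{Hom}(W,V))=\det A_W(V).$$

**Corollary 3.3.** *For $m$ large and $n\gg m$, the function $\Delta$ is irreducible on $X_n\times X_m$, and its zero set dominates both factors.*

*Proof.* The function $\Delta(\cdot,W)$ is nonzero for every $W$ and irreducible for generic $W$. This gives irreducibility and dominance over $X_m$. If the zero set did not dominate $X_n$, then $\mathcal H(S\otimes W)$ would be independent of $W$. This contradicts Lemma 2.2(c) and Proposition 3.2(b). ∎

## 4. A polynomiality theorem

Keep $S$ and $A$ as in Proposition 3.2, and let $e_1,\dots,e_s$ be the standard basis of $E$. Write a homomorphism $f:S\otimes W\to V$ as the tuple of linear maps $f_q=f(e_q\otimes\cdot):W\to V$.

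**Proposition 4.1.** *Let $\mathcal N$ be an infinite, sufficiently rapidly increasing sequence of large integers. For $n\in\mathcal N$, let $Z_1,\dots,Z_s$ be rational maps from $X_n$ to $M_n(\mathbb C)$. Suppose that for all $m<n$ in $\mathcal N$, at a generic zero $(V,W)$ of $\Delta$,*
$$\sum_qZ_q(V)f_q=\sum_qf_qZ_q(W)\qquad\text{for all } f\in\mathrm{Hom}_F(S\otimes W,V).\tag{2}$$
*Then there are $r_q\in R$, independent of $n$, with $Z_q(V)=V(r_q)$.*

*Proof.* **Step 1: the $Z_q$ are regular.** Let $\Pi_n\subset X_n$ be the union of their polar hypersurfaces. Define
$$\Lambda(\xi)=\sum_q\bigl(Z_q(V)\xi_q-\xi_qZ_q(W)\bigr),\qquad \xi\in\mathrm{Hom}(W,V)^s.$$
By (2) and the irreducibility of $\Delta$, the poles of $\Lambda A_W(V)^{-1}$ lie in $(\Pi_n\times X_m)\cup(X_n\times\Pi_m)$.

Suppose $\Pi_m$ has a component $\Pi$, and fix $n>m$ in $\mathcal N$. Take the leading polar coefficient along $X_n\times\Pi$, on which $\Delta$ does not vanish identically. For generic $W\in\Pi$ we obtain a nonzero $e\in E\otimes W$ such that $eA_W(V)^{-1}$ is regular for $V\notin\Pi_n$.

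Let $A'$ be the smallest tight subpencil of $A_W$ containing $e$. Then $eA'(V)^{-1}$ is regular off $\Pi_n$, so there every $f\in\ker A'(V)$ kills $e$. By Lemma 2.2(a) and the minimality of $A'$, we get $f=0$ outside a further set of codimension 2. Thus all zeros of $\det A'$ lie in $\Pi_n$.

A minimal nonzero tight subpencil of $A'$ now gives a simple $T\subset S\otimes W$, of size at most $sm$, with $\mathcal H(T)\subset\Pi_n$. By Lemma 2.2(c) there are only finitely many such $T$. This contradicts Proposition 3.2(b), since $\Pi$ has codimension 1.

So all $\Pi_m$ are empty. Then $\Lambda A_W(V)^{-1}$ is regular, and (2) holds for all $V\in X_n$ and $W\in X_m$.

**Step 2: finitely many $W$.** For $W$ of dimension $m\in\mathcal N$, with basis $(v_j)$, define
$$\theta_W:R^s\to(S\otimes W)^m,\qquad\theta_W(a)=\Bigl(\sum_qa_q(e_q\otimes v_j)\Bigr)_j,$$
and put
$$\zeta_W=\Bigl(\sum_qe_q\otimes Z_q(W)v_j\Bigr)_j.$$
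For a finite set $\mathcal W$ of such representations, let $\theta_{\mathcal W}$ and $\zeta_{\mathcal W}$ be the corresponding tuples. We claim that $\zeta_{\mathcal W}\in\mathrm{im}\,\theta_{\mathcal W}$.

Otherwise Lemma 2.1, applied to the cokernel, gives a homomorphism $\phi$ to some $V\in X_n$, with $n\in\mathcal N$ large, that kills the image but not $\zeta_{\mathcal W}$. Let $\epsilon_q$ be the standard basis of $R^s$. Then (2) gives the contradiction
$$\phi(\zeta_{\mathcal W})=\sum_qZ_q(V)\,\phi(\theta_{\mathcal W}\epsilon_q)=0.$$

**Step 3: some $\theta_{\mathcal W}$ is injective.** Choose $\mathcal W$ so that the free module $I=\ker\theta_{\mathcal W}$ has least rank, and suppose $I\ne0$. For every finite $\mathcal W'$, minimality gives $\chi(\theta_{\mathcal W'}I)\le0$. Hence $\theta_{\mathcal W'}I$ is torsion.

Take $m\in\mathcal N$ large. On a dense open set $O\subset X_m$, the module $S\otimes W$ is simple and $\theta_WI\ne0$. For the latter it suffices that the matrices $W(g)$ be independent as $g$ ranges over the support of a nonzero element of $I$.

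By Corollary 3.3 there is a $V$ for which $\Delta(V,\cdot)$ vanishes on a hypersurface of $O$. By Proposition 3.2(b), this hypersurface contains $W_1,W_2,\dots$ with the $S\otimes W_j$ pairwise nonisomorphic.

The image of $I$ under $\theta_{\{W_1,\dots,W_t\}}$ is a semisimple torsion module in which each $S\otimes W_j$ occurs. Each of these maps nontrivially to $V$. So $\dim\mathrm{Hom}_F(I,V)\ge t$ for every $t$, which is impossible since $I$ is finitely generated.

**Conclusion.** By Steps 2 and 3, a single $a\in R^s$ satisfies $\theta_W(a)=\zeta_W$ for all $W$. Writing $a_q=\sum a_{q,g}g$, this says
$$\sum_{q,g}a_{q,g}\,ge_q\otimes W(g)=\sum_qe_q\otimes Z_q(W).$$
Apply linear functionals on $S$ dual to the $e_q$. ∎

## 5. The vanishing theorem

**Theorem 5.1.** *Let $S$ be a simple torsion module not of cyclic type. Suppose $S\otimes W\not\cong S^\vee\otimes W$ for every nonzero finite-dimensional $W$. If $G$ is $\mathrm{SL}_n$, $\mathrm{Sp}_{2n}$ or $\mathrm{SO}_n$ with $n$ large, then there is $\rho:F\to G$ with $\mathrm{Hom}_F(S,\mathfrak g)=0$.*

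Let $A$ be the stable pencil of $S$, and let $Q$ be one of $\mathrm{End}$, $\mathrm{Sym}^2$, $\bigwedge^2$. Put $\mathcal K(V)=\ker A(Q(V))$, and let $\mathcal K'(V)$ be the annihilator of the image of $A(Q(V))$. Let $c_n$ be their common generic, hence minimal, dimension on $X_n$.

### 5.1. A second-order form

Write
$$Q(V\oplus W)=Q(V)\oplus Q(W)\oplus Q(V,W).$$
We call the first two summands *pure* and the last *mixed*. Call $V,W$ *transverse* if $A(Q(V,W))$ is invertible. For any fixed $W$, a generic $V$ of large dimension is transverse to it.

For a transverse pair, choose linear maps $\alpha_i:W\to V$ and $\alpha_i':V\to W$ for $1\le i\le d$. Put $\gamma_i=\alpha_i+\alpha_i'$, and deform $\rho_0=V\oplus W$ by $\rho_t(x_i)=\exp(t\gamma_i)\rho_0(x_i)$. Expand
$$A(Q(\rho_t))=\mathcal A_0+t\mathcal A_1+t^2\mathcal A_2+\cdots,\qquad \mathcal A_1\xi=\sum_{i\ge1}A_i(\gamma_i\cdot x_i\xi).$$
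The operator $\mathcal A_1$ sends pure vectors to mixed ones. So for pure $z$ and $\beta$ we may define
$$\Omega_{VW}(z,\beta)=\langle z,(\mathcal A_2-\mathcal A_1\mathcal A_0^{-1}\mathcal A_1)\beta\rangle .$$
We regard $\Omega=\Omega_{VW}$ as a pairing of $\mathcal K'(V)\oplus\mathcal K'(W)$ with $\mathcal K(V)\oplus\mathcal K(W)$. Its two diagonal blocks are denoted $\Omega^V$ and $\Omega^W$.

Expanding a holomorphic family of kernel vectors to order $t^2$ shows:

$$\lim_{t\to0}\mathcal K(\rho_t)\ \text{ and }\ \lim_{t\to0}\mathcal K'(\rho_t)\ \text{ lie in the right and left kernels of }\Omega.\tag{3}$$

The same holds for several pairwise transverse blocks. In that case $\Omega$ is the sum of the forms of all pairs of blocks.

We also use an elementary fact about matrices:

$$\text{if }\operatorname{rank}(\Omega_0+t\Omega_1)\le\operatorname{rank}\Omega_0\text{ for all }t,\text{ then }\Omega_1(z,\beta)=0\text{ whenever }z\Omega_0=0,\ \Omega_0\beta=0.\tag{4}$$

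Call $W$ *admissible* if $A_W$ and $A_{W^*}$ are stable. The trivial module $\mathbb C$ is admissible, and so is a generic $W$ of large dimension.

For $Q=\mathrm{End}$, the mixed part is $\mathrm{Hom}(W,V)\oplus\mathrm{Hom}(V,W)$. For admissible $W$ and large $\dim V$, its two determinants cut out $\mathcal H(S\otimes W)$ and $\mathcal H(S^\vee\otimes W)$. These hypersurfaces are distinct by hypothesis and Lemma 2.2(c). We put $\delta=\Delta(V,W)$. For the other two choices of $Q$, the mixed part is $V\otimes W$, and we put $\delta=\Delta(V,W^*)$.

In every case the inverse of $A(Q(V,W))$ has a simple pole along $\delta=0$, with residue of rank one. Let $f$ and $h$ span the kernel and the annihilator of the image at a generic zero of $\delta$. Up to a nonzero factor, the residue of $\Omega(z,\beta)$ is
$$\langle z,\mathcal A_1f\rangle\,\langle h,\mathcal A_1\beta\rangle.\tag{5}$$

**Observation.** *For $0\ne z\in\mathcal K'(W)$, the first factor is a nonzero linear form in $\alpha'$. For $0\ne\beta\in\mathcal K(W)$, the second is a nonzero linear form in $\alpha$.*

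Indeed, $f$ is injective on the generator space by Lemma 2.2(b). So as $\alpha_i'$ varies, the $Q(W)^s$-component of $\gamma_i\cdot x_if$ takes every value. If the first factor vanished identically, then $zA_i=0$ for $i\ge1$. Since $z\in\mathcal K'(W)$, also $zA_0=0$, and so $z=0$. The argument for $\beta$ uses $h$ in the same way.

### 5.2. Stabilization

**Step 1.** *For admissible $W$ and all large $n$, the block $\Omega^W$ is nondegenerate for generic $V\in X_n$ and generic $\gamma$.*

As $V$ ranges over transverse modules of all dimensions and $\gamma$ varies, the forms $\Omega^W$ make up a vector space: rescale $\gamma$, and take direct sums of the $V$. Choose a form of maximal rank. If it is degenerate, (4) gives nonzero $z,\beta$ on which all these forms vanish. This contradicts (5) and the Observation.

So some $V$ works. To reach every large dimension, add a generic summand on which $\gamma$ is zero.

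**Step 2.** *The sequence $c_n$ is eventually equal to a constant $c$.*

Take $W=\mathbb C$ and generic $V\in X_n$, with $n$ large. By Step 1 the nullity of $\Omega$ is at most $c_n$. By (3), $c_{n+1}\le c_n$.

For $n$ in the constant range we obtain more. For small $t\ne0$, the spaces $\mathcal K(\rho_t)$ and $\mathcal K'(\rho_t)$ have dimension $c$. Since $\Omega^{\mathbb C}$ is nondegenerate, their limits project isomorphically onto $\mathcal K(V)$ and $\mathcal K'(V)$.

**Step 3.** *There is a module $U$ with $\dim\mathcal K(U)=c$ such that, for all large $n$ and generic $V\in X_n$ and $\gamma$, both diagonal blocks of $\Omega_{VU}$ are nondegenerate.*

Fix a large $n_0$ and a generic $V\in X_{n_0}$. By Step 1 we can choose a generic $U$ of much larger dimension for which $\Omega^V$ is nondegenerate. We may assume that $U$ is admissible and transverse to $\mathbb C$. Step 1 applied to $U$ handles the block $\Omega^U$ for all large $n$.

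For the block $\Omega^V$, use induction on $n\ge n_0$. Deform $V\oplus\mathbb C$ to $\rho_t$ as in Step 2. Extend the maps between $V$ and $U$ by zero on $\mathbb C$. By the last assertion of Step 2, the block $\Omega^{\rho_t}$ of $\Omega_{\rho_tU}$ converges to $\Omega^V$. It is therefore nondegenerate for small $t\ne0$, and hence generically on $X_{n+1}$.

**Step 4: an identity.** For each large $n$, fix a $\gamma$ as in Step 3. By (3), $\Omega_{VU}$ has nullity at least $c$. So its kernels are the graphs of isomorphisms
$$\mathcal K(U)\to\mathcal K(V),\ \ \beta\mapsto\beta(V),\qquad\quad \mathcal K'(U)\to\mathcal K'(V),\ \ z\mapsto z(V),$$
which depend rationally on $V$.

Take generic $V\in X_n$ and $W\in X_m$, with $m$ large and $n\gg m$, and take arbitrary maps $\alpha,\alpha'$ between them. By (3) for three blocks, the form
$$\Omega_{VU}+\Omega_{WU}+t\,\Omega_{VW}$$
has nullity at least $c$ for all $t$. At $t=0$ its restriction to the $V$ and $W$ blocks is nondegenerate. So its right kernel there consists exactly of the vectors $\beta+\beta(V)+\beta(W)$, and similarly on the left. By (4),
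$$\Omega_{VW}\bigl(z(V)+z(W),\,\beta(V)+\beta(W)\bigr)=0.$$

The hypersurface $\delta=0$ is irreducible and dominates both factors (Corollary 3.3). Our rational maps are therefore defined at its generic point, and we may take the residue (5). It follows that on this hypersurface at least one of the following holds:

$$\langle z(V)+z(W),\mathcal A_1f\rangle=0\quad\text{for all }z,\alpha,\alpha';\tag{6}$$

$$\langle h,\mathcal A_1(\beta(V)+\beta(W))\rangle=0\quad\text{for all }\beta,\alpha,\alpha'.\tag{7}$$

### 5.3. Proof of Theorem 5.1

**The functors $\mathrm{Sym}^2$ and $\bigwedge^2$.** With $\alpha=0$, only $z(W)$ contributes to (6). With $\alpha'=0$, only $\beta(W)$ contributes to (7). The Observation forces $c=0$. So $A(Q(V))$ is invertible for generic $V$ of large dimension.

**The functor $\mathrm{End}$.** By Ramsey's theorem, the same alternative, (6) or (7), holds for all pairs from some infinite, rapidly increasing sequence $\mathcal N$. The trace form identifies $\mathcal K'(V)$ with $\mathrm{Hom}_F(S^\vee,\mathrm{End}V)$.

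Suppose (6) holds. Put $Z_{iq}(V)=\sum_p(A_i)_{pq}\,x_i^{-1}\cdot z(V)_p$, where $F$ acts by conjugation. The left side of (6) equals
$$\sum_{i\ge1}\operatorname{tr}\Bigl((x_i^{-1}\cdot\alpha_i')\sum_q\bigl(f_qZ_{iq}(W)-Z_{iq}(V)f_q\bigr)\Bigr).$$
So for each $i\ge1$ the maps $Z_{iq}$ satisfy (2). By Proposition 4.1 they are evaluations of fixed elements of $R$. The same is true of $Z_{0q}=-\sum_{i\ge1}Z_{iq}$. Since the $A_i$ are jointly injective, $z(V)=V(r)$ for a fixed $r\in R^s$.

The dimensions in $\mathcal N$ are unbounded, so $r$ defines a homomorphism from $S^\vee$ to $R$ with the conjugation action. Decomposed by conjugacy classes, this module is $\mathbb C\cdot1$ plus a direct sum of modules $L(u,1)$. Since $S^\vee$ is simple and not of cyclic type, the entries of $r$ are scalars. Thus $\mathcal K'(V)$ consists of tuples of scalar matrices.

Suppose instead that (7) holds. Put $Y_{ip}(V)=\sum_q(A_i)_{pq}\,x_i\cdot\beta(V)_q$. Then (7) says
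$$\sum_pY_{ip}(W)h_p=\sum_ph_pY_{ip}(V)\qquad(i\ge1).$$
The transpose of this identity is (2) for $S^\vee$, $V^*$ and $W^*$. The same argument shows that $\mathcal K(V)$ consists of tuples of scalar matrices.

Either way $c=\dim\ker A(\mathbb C)$. Hence $A(\mathfrak{sl}(V))$ is invertible for generic $V$ of every large dimension. Rescaling the generators to have determinant 1 proves the theorem for $\mathrm{SL}_n$.

**Symplectic and orthogonal groups.** Map $F$ generically into the Levi subgroup $\mathrm{GL}(V)$, where $V$ is a maximal isotropic subspace. Then
$$\mathfrak g=\mathbb C1_V\oplus\mathfrak{sl}(V)\oplus Y\oplus Y^*,$$
with $Y=\mathrm{Sym}^2V$ or $\bigwedge^2V$, and with extra summands $V\oplus V^*$ in the odd orthogonal case. We have shown that $A$ is invertible on every summand except possibly $\mathbb C1_V$.

Deform in directions $\gamma_i\in Y\oplus Y^*$. As before, the limit of the kernel lies in the kernel of a second-order form on the summand $\mathbb C1_V$. Identify $\mathfrak g$ with its dual by an invariant form. By invariance, the second-order form is computed entirely from the brackets $[1_V,\gamma_i]$ and the pairing of $Y$ with $Y^*$.

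The element $-\frac12 1_V$ has the same brackets with $Y\oplus Y^*$ as the projection onto $\mathbb C$ has in $\mathrm{End}(Y\oplus\mathbb C)$. So our form is a nonzero multiple of the block $\Omega^{\mathbb C}$ of $\Omega_{Y\mathbb C}$, taken for the functor $\mathrm{End}$.

Call a module $Y'$ *good* if it is transverse to $\mathbb C$ and this block is nondegenerate for some $\gamma$. Goodness is an open condition, and it is preserved by adding summands transverse to $\mathbb C$. By Step 1, a generic $V'$ of large dimension is good. Hence $V'\otimes V''$ is good for trivial $V''$, and so for generic $V''$. When both dimensions are large, it follows that
$$Q(V'\oplus V'')=Q(V')\oplus Q(V'')\oplus(V'\otimes V'')$$
is good for $Q=\mathrm{Sym}^2$ and $Q=\bigwedge^2$. Therefore $Y$ is good for generic $V$, and the deformed representation has $\mathrm{Hom}_F(S,\mathfrak g)=0$. ∎

## 6. Minimal extensions

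Call $H<K$ a *minimal extension* if $H\ne K$, both are free of the same rank $k$, and no subgroup of rank at most $k$ lies strictly between them.

We use a theorem of Jaikin-Zapirain [JZ, Corollary 1.2]: *if a finitely generated $H\le F$ lies in no subgroup of smaller rank, then the Fox Jacobian of a basis of $H$ has independent rows over the universal division ring of fractions of $R$.*

**Proposition 6.1.** *Let $H<F$ be a minimal extension with $H$ malnormal. Then*
$$M=\ker(\mathbb C[F/H]\to\mathbb C)$$
*satisfies the hypotheses of Theorem 5.1.*

*Proof.* Let $w_1,\dots,w_d$ be a basis of $H$, and write $w_j-1=\sum_iJ_{ji}(x_i-1)$. The Fox Jacobian $J$ presents $M$, so $M$ is torsion by Jaikin-Zapirain's theorem. No $g\ne1$ has an eigenvector in $M$, since a nontrivial power of $g$ would then fix two cosets. So $M$ has no submodule of cyclic type.

*Simplicity.* Let $T\subset M$ be a simple torsion submodule, and put $N=M/T$. Write $[a]$ for the image of a coset $a$ in $\mathbb C[F/H]/T$. For $t=\sum t_aa\in T$ we have $\sum t_a=0$ and $\sum t_a[a]=0$. Hence
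$$\kappa(t):=\sum t_a[a]\otimes[a]=\sum t_a([a]-[H])\otimes([a]-[H])$$
defines a homomorphism $\kappa:T\to N\otimes N$.

Suppose $\kappa\ne0$. Then $T$ maps nontrivially to $S_1\otimes S_2$ for some composition factors $S_1,S_2$ of $N$. Let $m$ be large, and let $(W,f)$ be a generic pair for $S_2$ as in Lemma 2.2(b). By Lemma 2.1, the composite
$$T\to S_1\otimes S_2\xrightarrow{1\otimes f}S_1\otimes W$$
is nonzero. So $T$ embeds in $S_1\otimes W$ for $W$ in a dense subset of the hypersurface $\mathcal H(S_2)\subset X_m$.

By Proposition 3.2(b), $S_1$ is of cyclic type. Then $S_1\otimes S_2$ is induced from a cyclic subgroup. By Lemma 3.1(c), $T$ is of cyclic type, a contradiction.

So $\kappa=0$. This means that the functions on $F/H$ annihilating $T$ form a unital algebra. On any finite set of cosets, that algebra contains the indicator functions of the fibres of $a\mapsto[a]$. Therefore $T$ is spanned by the differences $a-b$ with $[a]=[b]$. In other words,
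$$T=\ker(\mathbb C[F/H]\to\mathbb C[F/L])$$
for a subgroup $L\supsetneq H$. Now $\mathbb C[F/L]$ is finitely presented, and $\chi(T)=0$ gives $\operatorname{rank}L=d$. So $L=F$ and $T=M$.

*Absence of self-duality.* The module $M^\vee$ is presented by $J^\vee$. By the definition of $J$, its generators $y_j$ satisfy $\sum_j(w_j^{-1}-1)y_j=0$. In a free $\mathbb C[H]$-module this equation has only the zero solution.

By malnormality $M$ is free over $\mathbb C[H]$, and hence so is $M\otimes\mathrm{End}W$. Thus
$$\mathrm{Hom}_F(M^\vee\otimes W,M\otimes W)=\mathrm{Hom}_F(M^\vee,M\otimes\mathrm{End}W)=0.\qquad∎$$

**Proposition 6.2.** *For a minimal extension $H<F$, one of the following holds.*

*(a) Restriction $\mathrm{Hom}(F,G)\to\mathrm{Hom}(H,G)$ is dominant for all simple $G$ of large rank.*

*(b) $H$ is not conjugacy closed. If $d=2$, then moreover $H$ is generated by two elements conjugate in $F$.*

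*Proof.* Dominance is invariant under isogeny, so we may take $G$ classical. If $H$ is malnormal, the differential of restriction is $J(\mathfrak g)$, and (a) follows from Proposition 6.1 and Theorem 5.1.

Otherwise $gag^{-1}=b$ for some $g\notin H$ and nontrivial $a,b\in H$. For any such $g$, the group $\langle H,g\rangle$ is a proper quotient of $H*\mathbb Z$. It therefore has rank at most $d$, and equals $F$.

Suppose some $g\notin H$ has a nontrivial power $g^t\in H$. By Borel's theorem, $\rho(g)^t$ generically has a maximal torus as centralizer, and so has finitely many $t$-th roots. Since $F=\langle H,g\rangle$, restriction is generically finite. This gives (a).

In the remaining case $H$ is closed under roots, so we may take $a,b$ not to be proper powers in $F$. They are not conjugate in $H$: otherwise some element of $Hg$ would centralize $a$, and so lie in $\langle a\rangle\subset H$.

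Form the connected graph with vertex set $F/H$ and edge set $F/\langle a\rangle$, where $y\langle a\rangle$ joins $yH$ to $yg^{-1}H$. Its boundary map is a surjection $L(a,1)\to M$. The module $M$ is nonzero and torsion, again by [JZ], and $L(a,1)$ is simple. So the boundary map is injective and the graph is a tree. Thus $F$ is the HNN extension $\langle H,g\mid gag^{-1}=b\rangle$.

Swarup's theorem [Sw] says that when such an extension is free, suitable $H$-conjugates of $a$ and $b$ lie in complementary free factors of $H$. For $d=2$ these factors are cyclic, so the two conjugates generate $H$. ∎

## 7. Proofs of the main theorems

Call a finitely generated $K\le F$ *strictly compressed* if every subgroup properly containing it has larger rank. Such a $K$ is malnormal, by the rank argument in the preceding proof. The next lemma uses the method of Arzhantseva and Ol'shanskii [AO].

**Lemma 7.1.** *Let $K$ be strictly compressed of rank $k<d$. There is $w\in F$ such that $K'=\langle K,w\rangle$ equals $K*\langle w\rangle$, is malnormal, and lies in no subgroup of rank at most $k+1$ other than $K'$ and possibly $F$.*

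*Proof.* Consider the finite connected folded graphs labelled by $x_1,\dots,x_d$ that have rank at most $d$, have at most two leaves, and are not the rose. In such a graph at most two vertices have full valence $2d$, and some vertex does not.

So every reduced word readable from a vertex extends, by a bounded number of letters, to a reduced word that is not readable from it. A random reduced word of length $t$ is therefore readable from a given vertex with probability $O(\eta^t)$, where $\eta<1$ and the constant depend only on $d$.

Choose a random reduced word $w$ of length $m^2$. Write $\Theta_L$ for the based Stallings graph of a subgroup $L$. With probability tending to 1:

1. no word of length $m$ occurs at two different positions in $w^{\pm1}$ (the usual small cancellation estimate);
2. no subword of $w$ of length $m$ is readable in $\Theta_K$;
3. $w$ is not readable in any graph as above with at most $m^{3/2}$ edges, since there are only $e^{O(m^{3/2}\log m)}$ such graphs.

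Fix such a $w$, with $m$ large. If $K'=F$, all assertions are clear, so assume $K'\neq F$.

Let $K'\le L<F$ with $\operatorname{rank}L\le k+1$. By property 3, the loop $w$ covers more than $m^{3/2}$ edges of $\Theta_L$. The number of branch points and the size of the image of $\Theta_K$ are bounded. So $w$ traverses an unbranched arc of length $m$ outside that image, and by property 1 it does so exactly once.

Deleting the arc gives $L=L_0*\langle w\rangle$, with $K\le L_0$ and $\operatorname{rank}L_0\le k$. Hence $L_0=K$ and $L=K'=K*\langle w\rangle$.

By properties 1 and 2, $\Theta_{K'}$ is obtained from $\Theta_K$ by attaching an arc $\tau$ of length at least $m^2-4m$, possibly through a stem of length less than $m$. If $K'$ were not malnormal, two cyclically reduced loops at distinct vertices would have the same label. They cannot both lie in $\Theta_K$, so the label of $\tau$ could be read along a different path $\tau'$. By property 2, $\tau'$ contains $m$ consecutive edges of $\tau$. Property 1 then forces $\tau'=\tau$, a contradiction. ∎

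**Corollary 7.2.** *If $K$ is strictly compressed, then $\mathrm{Hom}(F,G)\to\mathrm{Hom}(K,G)$ is dominant for all simple $G$ of large rank.*

*Proof.* Iterating Lemma 7.1 makes $K$ a free factor of a subgroup $H$ of rank $d$. Either $H=F$, or $H<F$ is a malnormal minimal extension. Apply Proposition 6.2, noting that malnormal subgroups are conjugacy closed. ∎

**Proof of Theorem A(2) and of (3)⇒(1) in Theorem B.** The case $k=1$ is Borel's theorem, so let $k\ge2$. Under either hypothesis, the words form a basis of a subgroup $H$ that lies in no subgroup of rank less than $k$.

In particular, $H$ lies in no proper free factor of an overgroup of rank $k$. By Takahasi's theorem [Ta], $H$ has only finitely many overgroups with that property. So there is a chain of minimal extensions
$$H=K_0<K_1<\dots<K_t$$
with $K_t$ strictly compressed.

Either hypothesis excludes alternative (b) of Proposition 6.2 at every step. By that proposition and Corollary 7.2, all the restriction maps are dominant in large rank. Their composite is $(w_1,\dots,w_k)$. ∎

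**The remaining implications.** In Theorem A(1), the map factors through the set of pairs of conjugate elements. That set has dimension at most $2\dim G-\operatorname{rank}G$.

In Theorem B, (1)⇒(2) is trivial. Suppose (3) fails for a subgroup $K$. If $\operatorname{rank}K<k$, the map factors through a variety of dimension less than $k\dim G$.

Otherwise $K$ has rank $k$ and contains $a,b$ that are conjugate in $F$ but not in $K$. Then $b$ is not conjugate to $a^{-1}$ either, since no nontrivial element of $F$ is conjugate to its inverse. By conjugacy separability of free groups, $b$ is not conjugate to $a^{\pm1}$ in some finite quotient of $K$. So $K$ has a representation $V$ such that $a$ and $b$ have different traces on $V\oplus V^*$.

Every classical group of large rank contains $\mathrm{GL}(V)$, acting as $V\oplus V^*$ plus a trivial module. Hence $\operatorname{tr}\rho(a)=\operatorname{tr}\rho(b)$ defines a proper subvariety of $\mathrm{Hom}(K,G)\cong G^k$. The word map factors through it, so (2) fails. ∎

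**Proof of Corollary C.** By Theorem A, it suffices to show that a subgroup $K=\langle u,gug^{-1}\rangle$ containing $w_1$ is generated by $w_1$ and a conjugate of $w_1$. By hypothesis $w_1$ is primitive in $L=\langle u,g\rangle$, so the claim is clear if $L$ is cyclic.

Otherwise $w_1$ has the class of $u^{\pm1}$ in $H_1(L)$. In a free group of rank 2, primitive elements with the same homology class are conjugate (Nielsen). The Stallings graph of $K$ in $L$ then shows that $w_1^{\pm1}$ is conjugate in $K$ to $u$ or to $gug^{-1}$. The claim follows. ∎

**Small rank must be excluded.** In $F(x,y,z)$ take
$$w_1=x^2y^{-1}xy,\qquad w_2=z\,(yxy^{-1}x^2)\,z^{-1}.$$
A word in two letters and its reverse have the same trace on $\mathrm{SL}_2$, so this pair is not dominant for $\mathrm{SL}_2$.

Suppose both words lie in $\langle u,gug^{-1}\rangle$, and put $L=\langle u,g\rangle$. By Kurosh's theorem, the intersections of $L$ with $\langle x,y\rangle$ and with $z\langle x,y\rangle z^{-1}$ are the cyclic free factors $\langle w_1\rangle$ and $\langle w_2\rangle$. These are not conjugate, so the same theorem shows that $w_1,w_2$ give a basis of $H_1(L)$. But both classes are multiples of the class of $u$, a contradiction. So the pair satisfies the hypothesis of Theorem A(2).
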